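\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator*{\E}{\mathbb E}
\newcommand{\relu}{\mathrm{ReLU}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\title{Three Neurons Are Hard to Learn:\\ The Quasi-Polynomial Complexity of Constant-Size ReLU Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
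\maketitle

\begin{abstract}
A single neuron can be learned in polynomial time under every distribution on the unit ball, provided that it equals the conditional mean of the label. Whether the same holds for a constant number of ReLUs has remained open. The best known algorithm, due to Goel and Klivans, is exponential in $1/\eps$, while the known hardness results for one hidden layer need a growing number of neurons, adversarial labels, or a proper learner.

We show that the answer is no. Under the sparse LPN assumption, one hidden layer of \emph{three} ReLUs cannot be learned in polynomial time, even improperly. We also show that the true complexity is quasi-polynomial: every ReLU network of constant size is learnable in time $\poly(d)\cdot\exp(\mathrm{polylog}(\Lambda/\eps))$, where $\Lambda$ is its Lipschitz constant. For networks that depend on two directions, the statistical query complexity is $\exp(\Theta(\log^2(1/\eps)))$ when $d,\Lambda\le1/\eps$. For $k$ neurons it is at least $\exp(\log^{\Omega(k)}(1/\eps))$, so no single power of the logarithm serves all constant sizes.
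\end{abstract}

\section{Introduction}

Which neural networks can be learned efficiently, with no assumption on the input distribution, is a basic question of computational learning theory. Large networks are cryptographically hard to learn \cite{KS09b,DV21}, and a single neuron is easy \cite{KS09a,KKKS11}. Little is known about networks with a fixed number of neurons.

We study such networks as probabilistic concepts \cite{KS94}: the network gives the conditional mean of the label. This is the usual well-specified model for regression and for classification with stochastic labels.

\begin{definition}[ReLU networks]\label{def:net}
A \emph{$k$-neuron network} is a function $f=\psi\circ\mathcal N:\R^d\to[0,1]$. Here $\mathcal N$ is a feedforward circuit with $k$ gates $\relu(t)=\max(t,0)$, in which the output and the argument of each gate are affine in the input and the earlier gates. The \emph{link} $\psi:\R\to[0,1]$ is continuous and nondecreasing. The \emph{rank} of the network is the dimension of the span of its input weight vectors, which is at most $k+1$. We write $\Lambda\ge1$ for a bound on the Lipschitz constant of $f$.
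\end{definition}

\begin{definition}[Distribution-free learning of probabilistic concepts]\label{def:learn}
The learner receives i.i.d.\ examples $(x,y)$ from an unknown distribution with $\|x\|_2\le1$, $y\in[0,1]$ and $\E[y\mid x]=f(x)$, for an unknown network $f$. It \emph{learns to error $\eps$} if, with probability at least $2/3$, it outputs an efficiently evaluable hypothesis $h$ with values in $[0,1]$ and $\E[(h(x)-f(x))^2]\le\eps$.
\end{definition}

In this model, Isotron and GLMtron learn one neuron in polynomial time \cite{KS09a,KKKS11}. Goel and Klivans \cite{GK19} extended this to a hidden layer of sigmoids with unit-norm weights. For $k$ ReLUs and an $L$-Lipschitz link, however, their bound is $2^{O(kL/\eps)}$. This leaves the question that we address: \emph{can a constant number of ReLUs be learned in polynomial time under every distribution, and if not, how much time is needed?}

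\subsection{Our Results}

\paragraph{Hardness for Three Neurons} Our main result answers the first part in the negative.

\begin{theorem}[Three neurons are hard; see Theorem~\ref{thm:lpn} for the full version]\label{thm:i1}
Under the sparse LPN assumption, no algorithm learns networks with one hidden layer of three ReLUs in time $g(\eps)\cdot\poly(d,\Lambda)$, for any function $g$. Moreover, no algorithm learns them in time $\poly(d,1/\eps)$ when all weight vectors have norm at most one.
\end{theorem}

The labels in the hard instances are Boolean, and the link is the identity on all values that occur. To our knowledge, this is the first superpolynomial lower bound for improperly learning one hidden layer of constant width in a well-specified model.

\paragraph{A Quasi-Polynomial Algorithm} The exponential dependence on $1/\eps$ in \cite{GK19} is nevertheless unnecessary for constant size.

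\begin{theorem}[Learning constant-size networks; see Theorem~\ref{thm:alg} for the full version]\label{thm:i2}
For every fixed $k$, networks with $k$ neurons and rank $r$, of any depth and with an unknown link, can be learned in time $d\cdot\exp\bigl(O(\log^{2^{r-1}}(\Lambda/\eps))\bigr)$.
\end{theorem}

\paragraph{Tight Bounds and a Hierarchy} In the statistical query (SQ) model \cite{Kea98}, we show that the exponent $2$ for rank two is optimal, and that the exponent must grow with the size of the network.

\begin{theorem}[SQ lower bounds; see Theorem~\ref{thm:sq} for the full version]\label{thm:i3}
Let $d,\Lambda\le1/\eps$. Learning one hidden layer of three ReLUs, of rank two, has SQ complexity $\exp(\Theta(\log^2(1/\eps)))$. For every fixed $r\ge2$, learning one hidden layer of $2r$ ReLUs has SQ complexity $\exp(\Omega(\log^{(r+1)/2}(1/\eps)))$.
\end{theorem}

\begin{table}[t]
\centering\small
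\begin{tabular}{cccc}
\toprule
\textbf{Network} & \textbf{SQ Lower Bound} & \textbf{Runtime} & \textbf{References}\\
\midrule
One neuron & & $\poly(1/\eps)$ & \cite{KS09a,KKKS11}\\
One hidden layer & & $\exp(\poly(1/\eps))$ & \cite{GK19}\\
Three neurons, rank two & $\exp(\Omega(\log^2\frac1\eps))$ & $\exp(O(\log^2\frac1\eps))$ & This work\\
$k\ge4$ neurons & $\exp(\Omega(\log^{(k+1)/4}\frac1\eps))$ & $\exp(O(\log^{2^k}\frac1\eps))$ & This work\\
\bottomrule
\end{tabular}
\caption{Complexity for a fixed number of neurons, with $d$ and all weights at most $\poly(1/\eps)$.}
\end{table}

Three questions remain. We do not decide whether two neurons can be learned in polynomial time. Our lower bounds use the randomness of the labels, so they do not cover noise-free data. Finally, for large $k$ the exponent is only located between $\Omega(k)$ and $2^k$.

\subsection{Technical Overview}

\subsubsection{Sign certificates}
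Earlier kernel algorithms approximate the network by a polynomial, which requires degree polynomial in $1/\eps$. We instead use polynomials to \emph{detect errors}. Suppose that we predict the value $\tau$, and put $F=f-\tau$. A \emph{certificate} for $F$ is a polynomial $W$ with
\begin{equation}\label{eq:cert}
W\cdot F\ \ge\ |F|-\eps .
\end{equation}
It may be enormous wherever it has the same sign as $F$. If the residuals $y-\tau$ are uncorrelated with $W$, then $\E|F|\le\eps$. An online forecaster can decorrelate its residuals from all polynomials of bounded norm at once, without knowing $W$. The cost of learning is therefore governed by the norm of the smallest certificate.

\subsubsection{Constructing certificates}
The sign of $F$ is determined by a constant number of hyperplanes. At distance $\delta$ from all of them, Newman's construction \cite{New64} gives a polynomial of the right sign and of norm $\exp(O(\log^2\frac1\delta))$. But labels may have zero margin, and a huge value of the wrong sign near a hyperplane violates \eqref{eq:cert}. We suppress the polynomial near the hyperplanes, and cover those regions by certificates built recursively inside them. Each dimension squares the logarithm of the norm.

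\subsubsection{Lower bounds from a flat region}
Consider the three-neuron network
\begin{equation}\label{eq:phi}
\varphi_\star(a,b)=\relu(a)-\relu(b)-\relu(a+b-2).
\end{equation}
It vanishes when $a,b\le0$. Near $(1,1)$ it is the minimum of two affine functions:
\begin{equation}\label{eq:min}
\varphi_\star(1+P-Q/2,\ 1-Q/2)=\min(P,Q)\qquad\text{for }|P|,|Q|\le\tfrac12.
\end{equation}
The sign of $\min(P,Q)$ is an intersection of two halfspaces, which has no low-degree representation \cite{MP69,She13}. By duality, some distribution near $(1,1)$ makes the labels uncorrelated with all low-degree polynomials. This is not yet a hard instance, because its \emph{unlabeled} examples reveal the hidden directions. We hide the distribution in a rare event, and send all other examples to the flat region. There the labels are fair coins, so we may adjust the marginal freely to cancel what was revealed.

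\subsubsection{Reducing from noisy parities}
Noisy parities can only simulate small perturbations of the uniform distribution, whereas the dual distribution is far from uniform. We generate its weights by counting instead. We add auxiliary bits, and let the rare event constrain their Hamming weights. The number of solutions can approximate any positive function of the original bits, up to scaling. Yet low-degree moments of the auxiliary bits remain low-degree polynomials in the original bits.

\subsection{Related Work}

\paragraph{Algorithms} Kernel methods for neural networks \cite{SSS11,ZLJ16,GKKT17,GK19} are distribution-free, and exponential in $1/\eps$ for ReLUs. Under Gaussian inputs much faster algorithms are known; see, e.g., \cite{CKM21}. Our learner is the defensive forecaster of Vovk, Takemura and Shafer \cite{VTS05,Vov07}, run with the kernel of \cite{SSS11}. What is new is the construction of the certificates.

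\paragraph{Hardness} Finding the weights of a constant-size network is NP-hard \cite{BR92,MR18}, but this does not restrict improper learners. With adversarial labels even one ReLU is hard \cite{GKKT17}. For noise-free labels, Daniely and Vardi \cite{DV21} rule out polynomial time for $\omega(1)$ neurons. For a fixed number of neurons their lower bound is a fixed polynomial.

\paragraph{Moment Matching} Our SQ bounds use hidden non-Gaussian directions \cite{DKS17} and duality, in the manner of \cite{DKPZ21}. The closest lower bound that we know is due to Diakonikolas, Ma, Ren and Tzamos \cite{DMRT25}. They prove SQ hardness for three-class linear classification with random label noise. Their third class has uninformative labels and absorbs the tails of the distribution, which is the role played by our flat region.

\paragraph{Rational Approximation} Newman's construction was used to sign-represent intersections of halfspaces in \cite{BRS95}, and to learn them in \cite{KOS04,KS08}. Those arguments need a margin. Telgarsky \cite{Tel17} approximates ReLU networks by rational functions.

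\section*{AI Disclosure}
This manuscript, including its proofs, was produced by an AI system and has not been independently refereed.

\section{Preliminaries}

\paragraph{Notation.} Logarithms are natural. A \emph{flat} is an affine subspace, and $B_R$ is the closed Euclidean ball of radius $R$. The \emph{cells} of a set of hyperplanes are the connected components of the complement of their union. On $\{\pm1\}^t$, we write $\chi_S$ for the parity on $S$ and $|v|$ for the number of entries equal to $-1$. For a polynomial $W=\sum_\alpha c_\alpha u^\alpha$, put
\[
\|W\|_R=\sum_\alpha|c_\alpha|R^{|\alpha|},\qquad \size(W)=\deg W+\log(2+\|W\|_1).
\]
Size is subadditive under sums and products. On $B_R\subseteq\R^r$, both $W$ and its gradient are bounded by $\exp(O_{r,R}(\size(W)))$. Algorithms are measured in arithmetic operations. All of our lower bounds use the link that clips $\frac12+t$ to $[0,1]$, and the clipping never takes effect on the examples.

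\paragraph{Statistical queries.} An SQ algorithm adaptively submits functions $q(x,y)\in[-1,1]$ and receives $\E q$ up to an adversarial additive error, the \emph{tolerance}. Its complexity is the larger of the number of queries and the inverse tolerance.

We use the following form of sparse LPN, also called noisy $K$-XOR; see \cite{Ale03,ABW10,BBTV25}. The known polynomial-time attacks need about $n^{K/2}$ samples.

\begin{assumption}[Sparse LPN]\label{ass}
There is a rational $\lambda\in(0,1)$ such that for every $c$ there is $K\ge2$ with the following property. Let $s\in\{\pm1\}^n$ be uniform. A planted sample is a pair $(i,e)$ with $i$ uniform in $[n]^K$, $e\in\{\pm1\}$ and $\E[e\mid i]=\lambda s_{i_1}\cdots s_{i_K}$. No probabilistic polynomial-time algorithm distinguishes $n^c$ planted samples from $n^c$ uniform pairs with constant advantage for all large $n$.
\end{assumption}

\begin{fact}\label{fact}
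We use five known facts.
\begin{enumerate}
\item (Gordan; Stiemke.) Let $\mathcal V$ be a linear space of functions on a finite set. If no member of $\mathcal V$ is strictly positive, some probability vector is orthogonal to $\mathcal V$. If the only nonnegative member is $0$, some strictly positive vector is orthogonal to $\mathcal V$.
\item \cite{MP69} The mean of $\chi_S(v)$ over $\{v:|v|=w\}$ is a polynomial in $w$ of degree at most $|S|$.
\item \cite{She13} Every polynomial that sign-represents the conjunction of two majorities, on disjoint sets of $n$ bits, has degree $\Omega(\log n)$.
\item (Legendre expansion.) If $V$ has $m$ variables and degree at most $D$, then $\sup_{[-1,1]^m}|V|\le(D+1)^{2m}\int_{[-1,1]^m}|V|$.
\item (Chebyshev expansion.) There is $B=B(r)$ such that, if $V$ has $r$ variables and degree at most $D$ with $D\ge1$, then $\sup|V|\ge e^{-BD}\|V\|_R$ on each of the cubes $[R/2,R]^r$ and $[-R,-R/2]^r$.
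\end{enumerate}
\end{fact}

\section{Hardness of learning three neurons}\label{sec:lpn}

In this section we prove Theorem~\ref{thm:i1}.

\begin{theorem}[Hardness from sparse LPN]\label{thm:lpn}
Under Assumption~\ref{ass}, for every $c\ge1$ there is a constant $\eps>0$ such that no algorithm running in time $d^c$ learns the networks
\[
f(x)=\tfrac12+\kappa\,\varphi_\star(\langle w_1,x\rangle,\langle w_2,x\rangle),\qquad 0<\kappa\le1,\quad\|w_1\|_2,\|w_2\|_2\le d/4,
\]
to error $\eps$ from labels in $\{0,1\}$.
\end{theorem}

These networks have $\Lambda\le d$, which gives the first part of Theorem~\ref{thm:i1}. For the second part, replace each label by a bit of mean $\frac12+(y-\frac12)/d$. By homogeneity, the new conditional mean is a three-neuron network with weights of norm at most one. Learning it to error $\eps/d^2$ learns $f$ to error $\eps$.

The reduction is based on a distribution over constantly many bits.

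\begin{lemma}[Local distribution]\label{lem:local}
For every $D\ge1$ and rational $\lambda\in(0,1)$, there are an integer $t$, quadratic polynomials $A_1,A_2$ on $\{\pm1\}^t$, a number $\kappa\in(0,1]$, and a density $\mu>0$ with respect to the uniform measure, with the following properties. The function $F=\kappa\varphi_\star(A_1,A_2)$ is not identically zero and satisfies $|F|\le\frac12$. Moreover,
\[
\mu=1+\sum_{|S|\ge D}\alpha_S\chi_S,\qquad 2\mu F=\sum_{|S|\ge D}\beta_S\chi_S,\qquad\sum_S(|\alpha_S|+|\beta_S|)\lambda^{-|S|}\le1,
\]
with rational $\alpha_S,\beta_S$.
\end{lemma}

The lemma is proved in Appendix~\ref{app:local}. We first derive the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:lpn} assuming Lemma~\ref{lem:local}]
Take $K$ from Assumption~\ref{ass} for $n^{3c+3}$ samples, and apply the lemma with $D=K^2$. Put $\eps=\frac12\E[\mu F^2]>0$. Suppose that a learner as in the statement exists.

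\noindent\textbf{Part 1: The learning problem.} Given $s\in\{\pm1\}^n$, draw $(\zeta,b)\in\{\pm1\}^t\times\{\pm1\}$ with density
\begin{equation}\label{eq:dens}
\mu(\zeta)(1+2bF(\zeta))=1+\sum_S\alpha_S\chi_S(\zeta)+b\sum_S\beta_S\chi_S(\zeta).
\end{equation}
Independently draw $i\in[n]^t$ uniformly, and set $\rho_j=\zeta_js_{i_j}$. With $\mathbf e_1,\dots,\mathbf e_n$ the standard basis, let
\[
X=(1,\rho_1\mathbf e_{i_1},\dots,\rho_t\mathbf e_{i_t}),\qquad x=\frac{X\otimes X}{t+1},\qquad y=\frac{1+b}2 .
\]
Then $\|x\|_2=1$, and $d=(tn+1)^2\le n^3$ for large $n$. Each $\zeta_j=\rho_js_{i_j}$ is linear in $X$. Hence $A_1(\zeta)$ and $A_2(\zeta)$ are linear forms in $x$ with coefficients $O(1)$, and so with norm $O(\sqrt d)\le d/4$. Thus $\E[y\mid x]=\frac12+F(\zeta)$ is a network of the required form.

\noindent\textbf{Part 2: Simulation.} Guess $s_1$. Keeping the samples with $i_K=1$ and multiplying $e$ by the guess yields samples of arity $K-1$. Every $j\ge K^2$ is a sum of terms equal to $K$ or $K-1$. By concatenating indices, multiplying labels, and adding noise, we therefore obtain samples $(i,e)$ of any fixed arity $j\ge D$ with $\E[e\mid i]=\lambda^js_{i_1}\cdots s_{i_j}$.

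To produce one example, select the term $\alpha_S$ with probability $|\alpha_S|\lambda^{-|S|}$ and the term $\beta_S$ with probability $|\beta_S|\lambda^{-|S|}$. With the remaining probability, draw $(i,\rho,b)$ uniformly. If a term is selected, take a fresh sample $(i_S,e)$ of arity $|S|$ and draw the other indices uniformly. Then draw $(\rho,b)$ uniformly subject to
\[
\chi_S(\rho)=\mathrm{sign}(\alpha_S)\,e\qquad\text{or}\qquad b\,\chi_S(\rho)=\mathrm{sign}(\beta_S)\,e,
\]
respectively. Suppose that the samples are planted and the guess is correct. The resulting densities are $1+\mathrm{sign}(\alpha_S)\lambda^{|S|}\chi_S(\zeta)$ and $1+\mathrm{sign}(\beta_S)\lambda^{|S|}b\chi_S(\zeta)$, so the mixture has density \eqref{eq:dens}. If the samples are uniform, then $y$ is a fair bit independent of $x$. With probability $1-o(1)$, the available samples suffice to produce $n^{3c}+n$ examples.

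\noindent\textbf{Part 3: The distinguisher.} Run the learner for at most $d^c$ steps, and obtain $h$. On $n$ further examples, estimate $\Gamma=\E[(h-\frac12)(y-\frac12)]$. In the uniform case $\Gamma=0$. In the planted case, expanding the square gives
\begin{equation}\label{eq:corr}
\E[(h-f)^2]\ \ge\ \E[(f-\tfrac12)^2]-2\Gamma ,
\end{equation}
so $\Gamma\ge\eps/2$ whenever the learner succeeds. Try both guesses for $s_1$, and accept if either estimate exceeds $\eps/4$. This has advantage $2/3-o(1)$, contradicting Assumption~\ref{ass}.
\end{proof}

\section{Learning constant-size networks in quasi-polynomial time}\label{sec:alg}

We present the algorithm in Subsection~\ref{sec:a1}, bound its regret in Subsection~\ref{sec:a2}, and prove the learning guarantee in Subsection~\ref{sec:a3}. Throughout, $k$ and $r\ge1$ are fixed. We set $e_{-1}=e_0=1$ and $e_s=2^{s-1}$ for $s\ge1$.

\subsection{Learning algorithm via defensive forecasting}\label{sec:a1}

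For an integer $J$, define the tent functions $\lambda_j(g)=\max(0,1-|Jg-j|)$ for $j=0,\dots,J$. They sum to one on $[0,1]$. For $\|x\|_2\le1$ and $g\in[0,1]$, define
\[
\Psi(x,g)=(\lambda_j(g))_{j=0}^J\otimes\bigoplus_{i\ge0}2^{-(i+1)/2}x^{\otimes i},\qquad
\langle\Psi(x,g),\Psi(x',g')\rangle=\frac{\sum_j\lambda_j(g)\lambda_j(g')}{2-\langle x,x'\rangle}.
\]
In particular, $\|\Psi\|_2\le1$.

\begin{algorithm}[H]
\caption{Algorithm for learning constant-size networks.}\label{alg}
\begin{algorithmic}[1]
\State \textbf{Input:} Examples $(x_1,y_1),\dots,(x_T,y_T)$ and a grid size $J$.
\State Initialize $Z_1=0$.
\For{$t=1,\dots,T$}
\State Let $\Phi_t(x,g)=\langle Z_t,\Psi(x,g)\rangle$.
\State Define $h_t(x)=0$ if $\Phi_t(x,0)\le0$, and otherwise $h_t(x)=1$ if $\Phi_t(x,1)\ge0$.
\State In the remaining case, let $h_t(x)$ be the smallest root of $\Phi_t(x,\cdot)$.
\State Update $Z_{t+1}=Z_t+(y_t-h_t(x_t))\,\Psi(x_t,h_t(x_t))$.
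\EndFor
\State \Return $h=T^{-1}\sum_th_t$.
\end{algorithmic}
\end{algorithm}

The vector $Z_t$ is stored implicitly as a sum. The function $\Phi_t(x,\cdot)$ is piecewise linear, and its values at the grid points are computed from the kernel in $O(td+J)$ operations.

\subsection{No-regret bound}\label{sec:a2}

\begin{lemma}[cf.\ \cite{VTS05,Vov07}]\label{lem:regret}
For every sequence of examples, $\|Z_{T+1}\|_2\le\sqrt T$.
\end{lemma}
\begin{proof}
By the definition of $h_t$, we have $(y-h_t(x))\Phi_t(x,h_t(x))\le0$ for all $x$ and all $y\in[0,1]$. Hence $\|Z_{t+1}\|_2^2\le\|Z_t\|_2^2+1$.
\end{proof}

\subsection{Learning guarantee}\label{sec:a3}

\begin{theorem}[Quasi-polynomial learning]\label{thm:alg}
There is $C=C(k,r)$ such that the following holds for $\eps,\delta\in(0,\frac12)$. Set
\[
M=\exp\bigl(C\log^{e_r}(\Lambda/\eps)\bigr),\qquad J=\lceil16M/\eps\rceil,\qquad T=\bigl\lceil16M^2(J+1+2\log\tfrac1\delta)/\eps^2\bigr\rceil .
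\]
If $\E[y\mid x]=f(x)$ is a $\Lambda$-Lipschitz $k$-neuron network of rank at most $r$, then with probability at least $1-\delta$, Algorithm~\ref{alg} returns $h$ with $\E|h(x)-f(x)|\le\eps$. Training and evaluation take $O(T^2d)$ operations.
\end{theorem}

Call $F:\R^r\to[-1,1]$ \emph{$N$-polyhedral} if it is $1$-Lipschitz and there are at most $N$ hyperplanes such that, on each of their cells, either $F\ge0$ or $F\le0$. The main step is the following lemma, proved in Appendix~\ref{app:cert}.

\begin{lemma}[Sign certificates]\label{lem:cert}
If $F$ is $N$-polyhedral and $\eps\in(0,\frac12)$, there is a polynomial $W$ with $WF\ge|F|-\eps$ on $B_1$. It has size $O_{r,N}(\log^{e_r}\frac1\eps)$ and degree $O_{r,N}(\log^{e_{r-1}}\frac1\eps)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:alg} assuming Lemma~\ref{lem:cert}]
Write $f(x)=\varphi(Ux)$, where $U$ has at most $r$ orthonormal rows and $\varphi=\psi\circ\mathcal N$ is a $\Lambda$-Lipschitz $k$-neuron network.

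\noindent\textbf{Part 1: Level sets.} Fix $\tau\in[0,1]$. Either $\psi-\tau$ has one weak sign everywhere, or there is $\theta$ such that $\psi(t)-\tau$ has the weak sign of $t-\theta$. The argument of each gate, and also $\mathcal N-\theta$, equals one of at most $2^k$ affine functions, according to which gates are active. Consider the zero sets of the nonconstant ones. On each of their cells, induction over the gates shows that the set of active gates and the sign of $\mathcal N-\theta$ are constant. Hence $(\varphi-\tau)/\Lambda$ is $(k+1)2^k$-polyhedral.

\noindent\textbf{Part 2: The comparator.} Apply Lemma~\ref{lem:cert} with error $\eps/(8\Lambda)$ at each level $\tau=j/J$. We obtain polynomials $W_j$ with
\[
W_j(Ux)\,(f(x)-j/J)\ge|f(x)-j/J|-\eps/8\qquad(\|x\|_2\le1).
\]
A monomial of degree $i$ in $Ux$ is a linear functional of $2^{-(i+1)/2}x^{\otimes i}$ of norm $2^{(i+1)/2}$. So, for $C$ large, each $W_j(Ux)$ is a linear functional of $\bigoplus_i2^{-(i+1)/2}x^{\otimes i}$ of norm at most $M$. In particular $|W_j(Ux)|\le M$. Therefore
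\[
W(x,g):=\sum_j\lambda_j(g)W_j(Ux)=\langle w,\Psi(x,g)\rangle,\qquad\|w\|_2\le M\sqrt{J+1},\qquad|W|\le M .
\]
If $\lambda_j(g)>0$, then $|g-j/J|\le1/J$. Since $(M+1)/J\le\eps/8$, it follows that
\begin{equation}\label{eq:comp}
W(x,g)\,(f(x)-g)\ge|f(x)-g|-\eps/4\qquad\text{for all }g\in[0,1].
\end{equation}

\noindent\textbf{Part 3: Error.} Let $Y_t=W(x_t,h_t(x_t))(y_t-h_t(x_t))$. The function $h_t$ depends only on earlier examples, and $\E[y_t\mid x_t]=f(x_t)$. By \eqref{eq:comp}, the conditional mean of $Y_t$ given the past is at least $\E_x|f-h_t|-\eps/4$. Moreover, $|Y_t|\le M$ and $\sum_tY_t=\langle w,Z_{T+1}\rangle$. By convexity, Azuma's inequality and Lemma~\ref{lem:regret}, with probability at least $1-\delta$,
\[
\E_x|f-h|\le\frac1T\sum_t\E_x|f-h_t|\le\frac\eps4+M\sqrt{\frac{2\log(1/\delta)}T}+M\sqrt{\frac{J+1}T}\le\eps.\qedhere
\]
\end{proof}

\begin{remark}[SQ implementation]\label{rem:sq}
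Truncate $\Psi$ at the degree given by Lemma~\ref{lem:cert}. Replace the update by an estimate of $\E[(y-h_t(x))\Psi(x,h_t(x))]$ with Euclidean error at most $1/T$, obtained with one query per coordinate. Then $\|Z_t\|_2\le2T$, so $\|Z_{t+1}\|_2^2\le\|Z_t\|_2^2+8$. By \eqref{eq:comp}, the error is at most $\eps/4+\|w\|_2(\sqrt{8T}+1)/T$, which is at most $\eps$ after increasing $T$ by a constant factor. For $r=2$ and $d,\Lambda\le1/\eps$, the degree is $O(\log\frac1\eps)$. The SQ complexity is then $\exp(O(\log^2\frac1\eps))$, which is the upper bound in Theorem~\ref{thm:i3}.
\end{remark}

\section{Statistical query lower bounds}\label{sec:sq}

Besides $\varphi_\star$, we use the networks with $2r$ neurons
\[
\varphi_r(u)=\sum_{i=1}^r\omega(u_i),\qquad\omega(t)=2\,\relu(t+1)-\relu(t+2).
\]
Note that $\omega(t)=t$ for $t\ge-1$, and $\omega(t)=0$ for $t\le-2$.

\begin{theorem}[SQ lower bounds]\label{thm:sq}
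Let $(\varphi,a)$ be $(\varphi_\star,2)$ or $(\varphi_r,\frac{r+1}2)$ with $r\ge2$. Consider networks $\frac12+\kappa\varphi(\langle w_1,x\rangle,\langle w_2,x\rangle,\dots)$ with $d,\Lambda\le1/\eps$ and labels in $\{0,1\}$. As $\eps\to0$, every SQ algorithm that learns them to error $\eps$ has complexity $\exp(\Omega(\log^a\frac1\eps))$.
\end{theorem}

Both cases follow from one property of $\varphi$.

\begin{definition}[Exponent]\label{def:exp}
A Lipschitz function $\varphi:\R^r\to\R$ \emph{has exponent} $a>1$ if it vanishes on $(-\infty,-2]^r$ and there are constants $c,c_0>0$ as follows. For every large odd $n$, with $S=c_0\log^an$, some probability measure $\pi$ on $[-n^c,n^c]^r$ satisfies
\[
\E_\pi[\varphi^2]\ge n^{-c},\qquad\bigl|\E_\pi[u^\alpha\varphi(u)]\bigr|\le e^{-S}n^{c(|\alpha|+1)}\quad\text{for all multi-indices }\alpha.
\]
\end{definition}

\begin{lemma}[Witnesses]\label{lem:wit}
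The network $\varphi_\star$ has exponent $2$. For $r\ge2$, the network $\varphi_r$ has exponent $(r+1)/2$.
\end{lemma}

Let $m=r+1$. Let $\gamma$ be the standard Gaussian measure on $\R^m$, and let $H_\alpha$ be its orthonormal Hermite polynomials.

\begin{lemma}[Gaussian embedding]\label{lem:emb}
If $\varphi$ has exponent $a$, there is an integer $C\ge1$ such that the following holds for large odd $n$. There are a quadratic map $u:\R^m\to\R^r$ with coefficients at most $n^C$ in absolute value, a number $\kappa\in(0,1]$, and a probability measure $\nu$ such that $F=\kappa\,\varphi\circ u$ satisfies:
\begin{enumerate}
\item $|F|\le\frac12$, $\ \E_\nu[F^2]\ge n^{-C}$, and $d\nu/d\gamma\le e^{Cn}$.
\item The numbers $a_\alpha=\E_\nu H_\alpha-\E_\gamma H_\alpha$ and $b_\alpha=2\E_\nu[FH_\alpha]$ are at most $e^{-S}n^{C(|\alpha|+1)}$ in absolute value.
\end{enumerate}
\end{lemma}

We prove both lemmas in Appendix~\ref{app:sq}.

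\begin{proof}[Proof of Theorem~\ref{thm:sq} assuming Lemmas~\ref{lem:wit} and~\ref{lem:emb}]
Let $N=n^{4C+4}$, and let $s_0,\dots,s_r$ be independent and uniform in $\{\pm N^{-1/2}\}^N$. For $X=(X_0,\dots,X_r)\in(\R^N)^m$, put $g_i=\langle s_i,X_i\rangle$. The \emph{null} distribution draws $X$ from the standard Gaussian and $b\in\{\pm1\}$ uniformly. The \emph{planted} distribution has density
\[
L_s(X,b)=\frac{d\nu}{d\gamma}(g)\,(1+2bF(g))=1+\sum_\alpha(a_\alpha+b\,b_\alpha)H_\alpha(g)
\]
with respect to the null. Inner products below are taken under the null.

\noindent\textbf{Part 1: Correlations.} For an independent copy $s'$,
\[
\langle L_s-1,L_{s'}-1\rangle=\sum_\alpha(a_\alpha^2+b_\alpha^2)\prod_i\langle s_i,s_i'\rangle^{\alpha_i}.
\]
By Hoeffding's inequality, all $|\langle s_i,s_i'\rangle|$ are at most $n^{-2C}/2$, except with probability $2me^{-n^4/8}$. On that event the sum is at most $2^{m+1}n^{2C}e^{-2S}$ in absolute value, and it is always at most $e^{O(n)}$. Now let $|q|\le1$, and let $\sigma_s$ be the sign of $\langle q,L_s-1\rangle$. By Cauchy--Schwarz,
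\begin{equation}\label{eq:dev}
\E_s|\langle q,L_s-1\rangle|\le\bigl\|\E_s\sigma_s(L_s-1)\bigr\|_2\le\Bigl(\E_{s,s'}|\langle L_s-1,L_{s'}-1\rangle|\Bigr)^{1/2}\le n^{O(1)}e^{-S}.
\end{equation}

\noindent\textbf{Part 2: The learning problem.} Condition on $\|X\|_2^2\le2mN$. The complementary event has probability at most $e^{O(n)-\Omega(N)}$ under either distribution. So the conditioning changes bounded expectations by at most $e^{-n}$, and \eqref{eq:dev} persists. It does not change the law of $b$ given $X$. Set
\[
x=\frac{(1,X)\otimes(1,X)}{1+2mN},\qquad y=\frac{1+b}2 .
\]
Then $\|x\|_2\le1$, and each coordinate of $u(g)$ is a linear form in $x$ of norm $n^{O(1)}$. Thus $f(x)=\E[y\mid x]=\frac12+F(g)$ is a network of the stated form. For some constant $C'$, we have $d,\Lambda\le n^{C'}$ and $\E[F^2]\ge2n^{-C'}$. Given $\eps$, choose the largest odd $n$ with $n^{C'}\le1/\eps$. Then $S=\Theta(\log^a\frac1\eps)$.

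\noindent\textbf{Part 3: Answering the queries.} Suppose that an algorithm makes at most $e^{S/4}$ queries of tolerance $e^{-S/4}$. Fix its random bits and answer every query by its null expectation. The queries and the output $h$ are then independent of $s$. By \eqref{eq:dev} and Markov's inequality, all answers are valid with probability $1-o(1)$ over $s$. The function $(h-\frac12)(y-\frac12)$ has null mean zero, so its planted mean is also at most $e^{-S/4}$ with probability $1-o(1)$. By \eqref{eq:corr}, we then have $\E[(h-f)^2]\ge2\eps-2e^{-S/4}>\eps$. Hence, for some $s$, the algorithm fails with probability $1-o(1)$.
\end{proof}

\appendix

\section{Hardness of learning three neurons: proofs in Section~\ref{sec:lpn}}\label{app:local}

For odd $m$ and $z\in\{\pm1\}^{2m}$, put
\[
P(z)=\frac{z_1+\dots+z_m}{2m},\qquad Q(z)=\frac{z_{m+1}+\dots+z_{2m}}{2m}.
\]
Let $\Gamma_m\subseteq[-\frac12,\frac12]^2$ be the grid of values of $(P,Q)$. On this grid, $|\min(P,Q)|\ge1/(2m)$.

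\subsection{Proof of Lemma~\ref{lem:local}}

\begin{proof}
The proof has three parts.

\noindent\textbf{Part 1: A positive dual weight.} We claim that for some odd $m$ there is a positive rational function $\pi$ on $\{\pm1\}^{2m}$ with
\begin{equation}\label{eq:orth}
\sum_z\pi(z)\min(P(z),Q(z))\,V(z)=0\qquad\text{whenever }\deg V\le D .
\end{equation}
Suppose first that, for every odd $m$, some nonzero bivariate polynomial $W$ of degree at most $D$ satisfies $W\cdot\min(P,Q)\ge0$ on $\Gamma_m$. Normalize the coefficients and pass to a limit. This gives a nonzero $W$ satisfying the same inequality on all of $[-\frac12,\frac12]^2$. Write $W=Q^jW_1$ with $W_1(P,0)\not\equiv0$. At some $P>0$ with $W_1(P,0)\ne0$, the polynomial $W$ must change sign across $Q=0$, so $j$ is odd. At some such $P<0$ it cannot change sign, so $j$ is even. This is a contradiction.

By Fact~\ref{fact}(1), for some $m$ there are therefore positive weights on $\Gamma_m$ that annihilate $W\cdot\min(P,Q)$ for all $W$ of degree at most $D$. The constraints are rational, so the weights can be taken rational. Spread each weight evenly over its preimage in the cube. Fact~\ref{fact}(2) then gives \eqref{eq:orth}.

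\noindent\textbf{Part 2: Realizing the weight by counting.} Let $\ell=2m$. For an integer $M\ge\ell$ and $z^0\in\{\pm1\}^\ell$, put
\[
p(t)=\log\binom{2M}{M+t}-\log\binom{2M}M,\qquad\theta_{z^0}(z)=p(\dist(z,z^0)),
\]
where $\dist$ is the Hamming distance. The forward difference of $p$ is
\[
\Delta p(t)=\log\frac{M-t}{M+t+1}=-2\operatorname{artanh}\frac{t+1/2}{M+1/2}.
\]
All derivatives of $\operatorname{artanh}$ are positive on $(0,1)$. Hence $\Delta^jp(t)<0$ whenever $j\ge1$, $t\ge0$ and $t+j\le\ell$. The Fourier coefficient of $z\mapsto p(|z|)$ on a set of size $j$ is $(-\frac12)^j\E[\Delta^jp(\mathrm{Bin}(\ell-j,\frac12))]$. This is nonzero for $j\ge1$, and also for $j=0$ because $p<0$ on $\{1,\dots,\ell\}$. The translates $\theta_{z^0}$ therefore form a basis for the functions on the cube.

Expand $\log\pi$ in this basis and round the coefficients to integers. Then add a common integer to make them nonnegative, and call the results $n_{z^0}$. The rounding changes the function by at most $2^\ell\max_{0\le t\le\ell}|p(t)|$, which tends to zero as $M\to\infty$. The shift changes it by a constant, since $\sum_{z^0}\theta_{z^0}$ is constant. So, for large $M$, the function
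\[
w(z)=\prod_{z^0}\binom{2M}{M+\dist(z,z^0)}^{n_{z^0}}
\]
satisfies
\begin{equation}\label{eq:xi}
(1+\xi(z))\,w(z)=c\,\pi(z),\qquad\max_z|\xi(z)|\le2^{-\ell-1}\lambda^{\ell+D},
\end{equation}
for some rational $c>0$ and a rational function $\xi$ on the cube.

\noindent\textbf{Part 3: The distribution.} Let $\zeta=(z,z',v)$. Here $z'\in\{\pm1\}^D$, and $v$ consists of blocks $v_j\in\{\pm1\}^{2M}$. Each block has a center $z^j\in\{\pm1\}^\ell$, and each $z^0$ is the center of $n_{z^0}$ blocks. Define
\[
G(\zeta)=|z'|+\sum_j\bigl(|v_j|-M-\dist(z,z^j)\bigr)^2 .
\]
This is a quadratic polynomial with nonnegative integer values. For each $z$, exactly $w(z)$ pairs $(z',v)$ have $G=0$. Set
\[
A_1=1+P-Q/2-2G,\qquad A_2=1-Q/2-2G,\qquad\mu(\zeta)=1+\xi(z)\prod_{i=1}^Dz'_i .
\]
If $G\ge1$, then $A_1,A_2<0$. Together with \eqref{eq:min}, this gives $F=\kappa\min(P,Q)\,\mathbf 1\{G=0\}$. Hence $F\not\equiv0$, and $|F|\le\frac12$ for $\kappa\le1$.

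The function $\mu$ is a positive density. Its nonconstant Fourier terms have degree between $D$ and $D+\ell$, and there are at most $2^\ell$ of them. By \eqref{eq:xi}, $\sum_S|\alpha_S|\lambda^{-|S|}\le\frac12$.

Now fix $S$ with $|S|\le D$. Given $z$ and $G=0$, the string $z'$ is all ones, and the blocks are independent and uniform on their Hamming slices. The weight of each slice is affine in $z$. By Fact~\ref{fact}(2), $V(z)=\E[\chi_S(\zeta)\mid z,G=0]$ is a polynomial of degree at most $D$. Therefore
\[
\sum_\zeta\mu F\chi_S=\kappa\sum_z(1+\xi)\,w\,\min(P,Q)\,V=\kappa c\sum_z\pi\min(P,Q)\,V=0
\]
by \eqref{eq:xi} and \eqref{eq:orth}. So $\beta_S=0$ for $|S|\le D$. Finally, choose a rational $\kappa\in(0,1]$ small enough that $\sum_S|\beta_S|\lambda^{-|S|}\le\frac12$.
\end{proof}

\section{Learning constant-size networks: proofs in Section~\ref{sec:alg}}\label{app:cert}

Fix an $N$-polyhedral function $F$. In this appendix, constants depend only on $r$, the radius $R\ge1$, and the numbers of hyperplanes and flats involved.

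Every flat $V$ inherits at most $N$ hyperplanes, namely the given hyperplanes intersected with $V$, whenever the intersection is proper and nonempty. On each of their cells in $V$, the function $F$ has one weak sign. Indeed, a small displacement in a fixed generic direction moves every point of such a cell into one and the same cell of $\R^r$, and $F$ is continuous.

\subsection{Certificates away from the hyperplanes}

\begin{lemma}\label{lem:gen}
Let $V$ be a flat meeting $B_R$. Let $\mathcal H$ be a finite set of hyperplanes of $V$ such that $F$ has one weak sign on each cell. For $\delta\in(0,\frac12)$, there is a polynomial $G$ such that, on $V\cap B_R$:
\begin{enumerate}
\item $GF\ge-\delta$ everywhere;
\item $GF\ge|F|$ at points whose distance from every member of $\mathcal H$ is at least $\delta$.
\end{enumerate}
The degree of $G$ is $O(\log\frac1\delta)$. Its size is $O(\log\frac1\delta)$ if $\dim V\le1$, and $O(\log^2\frac1\delta)$ in general.
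\end{lemma}

\begin{proof}
Discard the hyperplanes that miss $B_R$, and call the others $H_1,\dots,H_\ell$. If none remain, take $G=\pm1$. Otherwise, choose affine functions $l_i$ with bounded coefficients such that $|l_i(u)|=\dist(u,H_i)/(2R)$ on $V$. Then $|l_i|\le1$ on $V\cap B_R$. Put $\delta_1=\delta/(2R)$. Assign to each cell a sign $\sigma\in\{\pm1\}$ with $\sigma F\ge0$ on it.

If $\dim V=1$, the $H_i$ are points. Take $G=\pm\prod_i(l_i/\delta_1)$, with the product over those points at which $\sigma$ changes. For the right choice of sign, $GF\ge0$ on $V\cap B_R$, and the second property holds.

In general, let $J=\lceil(\ell+1)\log_2(1/\delta_1)\rceil$, and define
\[
p(t)=\prod_{j=0}^J(t+2^{-j})^{2\ell}\ \ge0 .
\]
Let $t\in[2^{-J},1]$. Every factor satisfies $|2^{-j}-t|\le2^{-j}+t$. For an index with $2^{-j}\le t\le2^{1-j}$, we even have $|2^{-j}-t|\le(2^{-j}+t)/3$. Hence
\[
p(-t)\le9^{-\ell}p(t),\qquad p(t)\ge e^{-O(J^2)} .
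\]
For $b\in\{\pm1\}^\ell$, let $\sigma_b$ be the sign of the cell containing the points of $V\cap B_R$ at which every $l_i$ has sign $b_i$. If there are no such points, let $\sigma_b=1$. Put
\[
G_0(u)=\sum_b\sigma_b\prod_ip(b_il_i(u)).
\]
Suppose that $u\in V\cap B_R$ has all $|l_i(u)|\ge2^{-J}$, and let $\sigma$ be the sign of its cell. Then
\[
\sigma G_0(u)\ge\bigl(2-(1+9^{-\ell})^\ell\bigr)\prod_ip(|l_i(u)|)\ge e^{-O(J^2)} .
\]
Rescale $G_0$ so that $\sigma G_0\ge1$ at all such points. It has degree $O(J)$ and size $O(J^2)$. Now let
\[
G=G_0\cdot\Bigl(\delta_1^{-\ell}\prod_il_i\Bigr)^{2q}.
\]
If some $|l_i|<2^{-J}\le\delta_1^{\ell+1}$, then $|G|\le e^{O(J^2)}\delta_1^{2q}$. This is at most $\delta$ for a suitable integer $q=O(J)$. At all other points $GF\ge0$. If all $|l_i|\ge\delta_1$, then $\sigma G\ge1$. The degree of $G$ is $O(J)$, and its size is $O(J^2)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cert}}

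The lemma is the case of the single flat $\R^r$, with $R=1$, in the next statement.

\begin{proposition}
Let $V_1,\dots,V_m$ be flats of dimension at most $s$, let $R\ge1$ and $\eps\in(0,\frac12)$, and put $L=\log\frac1\eps$. There is a polynomial $W$ of size $O(L^{e_s})$ and degree $O(L^{e_{s-1}})$ such that $WF\ge|F|-\eps$ on $B_R\cap\bigcup_iV_i$.
\end{proposition}

\begin{proof}
We use induction on $s$ and then on $m$, for all $R$ simultaneously. If there are no flats, take $W=0$. We may assume that every flat meets $B_R$.

We repeatedly use one observation. If $W$ has size at most $S$, then $WF-|F|$ is $e^{O(S)}$-Lipschitz on $B_{R+1}$. So a certificate with error $\eta$ on $V\cap B_{R+1}$ has error at most $2\eta$ at all points of $B_R$ within distance $\eta e^{-O(S)}$ of $V$.

\noindent\textbf{Part 1: Nearly coincident flats.} Any $m-1$ of the flats have a certificate on $B_{R+1}$ with error $\eps/2$ and with the required size and degree. By the observation, it has error at most $\eps$ within some distance $\theta=\exp(-O(L^{e_s}))$ of those flats. For $i\ne j$, let
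\[
\theta_{ij}=\max_{u\in V_i\cap B_R}\dist(u,V_j).
\]
If some $\theta_{ij}\le\theta$, the certificate for the family without $V_i$ suffices. So assume that all $\theta_{ij}>\theta$.

Let $u_{ij}$ attain the maximum, and let $u'_{ij}$ be its projection onto $V_j$. Define
\[
a_{ij}(u)=\theta_{ij}^{-2}\,\langle u_{ij}-u'_{ij},\ u-u'_{ij}\rangle .
\]
This affine function vanishes on $V_j$, equals $1$ at $u_{ij}$, and has coefficients $O(1/\theta)$. On $V_i\cap B_R$, we have $|a_{ij}(u)|\le\dist(u,V_j)/\theta_{ij}\le1$.

\noindent\textbf{Part 2: The lower-dimensional skeleton.} Let $\mathcal H_i$ consist of the hyperplanes inherited by $V_i$, together with the zero sets in $V_i$ of those $a_{ij}$ that are nonconstant on $V_i$. Altogether these are at most $m(N+m)$ flats of dimension at most $s-1$. By induction, they have a certificate $W_0$ on $B_{R+1}$ with error $\eps/4$ and size $O(L^{e_{s-1}})$. For $s=0$, take $W_0=0$. By the observation, there is $\delta_0=\exp(-O(L^{e_{s-1}}))<\frac12$ such that $W_0F\ge|F|-\eps/2$ at points of $B_R$ within distance $\delta_0$ of any of these flats.

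Call $u\in V_i\cap B_R$ \emph{far} if its distance from every member of $\mathcal H_i$ is at least $\delta_0$. At a far point,
\begin{equation}\label{eq:far}
|a_{ij}(u)|\ge\delta_0/(4R)\qquad\text{for all }j\ne i.
\end{equation}
If the slope of $a_{ij}$ along $V_i$ is at least $1/(4R)$, this follows from the distance to its zero set. Otherwise $a_{ij}\ge\frac12$ on $V_i\cap B_R$, because $a_{ij}(u_{ij})=1$.

\noindent\textbf{Part 3: Combining the pieces.} Put
\[
M_0=\sup_{B_R}|W_0|,\qquad A=(M_0+1)(4R/\delta_0)^{2m},\qquad\delta=\min\{\delta_0,\eps/(2A)\}.
\]
Let $G_i$ be given by Lemma~\ref{lem:gen} for $V_i$, $\mathcal H_i$ and $\delta$, and define
\[
W=W_0+A\sum_iG_i\prod_{j\ne i}a_{ij}^2 .
\]
On $V_i$, all summands except the $i$th vanish. If $u\in V_i\cap B_R$ is not far, then
\[
WF\ge|F|-\eps/2-A\delta\ge|F|-\eps .
\]
If it is far, then \eqref{eq:far} gives $WF\ge-M_0|F|+(M_0+1)|F|=|F|$.

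Finally, $\log A$ and $\log\frac1\delta$ are $O(L^{e_{s-1}})$. We have $e_s=e_{s-1}$ for $s\le1$, and $e_s=2e_{s-1}$ for $s\ge2$. So each $G_i$ has degree $O(L^{e_{s-1}})$ and size $O(L^{e_s})$. Each $a_{ij}$ has size $O(\log\frac1\theta)=O(L^{e_s})$. The claimed bounds follow.
\end{proof}

\section{Statistical query lower bounds: proofs in Section~\ref{sec:sq}}\label{app:sq}

Throughout this appendix, $n$ is large and $L=\log n$.

\subsection{A lower bound on certificates}

\begin{lemma}\label{lem:hier}
For every $r\ge1$ there is $c_r>0$ as follows. If a polynomial $W$ satisfies $W\varphi_r\ge|\varphi_r|-\frac14$ on $[-n^{r-1},n^{r-1}]^r$, then $\log\|W\|_{n^r}\ge c_rL^{(r+1)/2}$.
\end{lemma}

\begin{proof}
For $r=1$, we have $W(1)\ge\frac34$ and $W(-1)\le-\frac34$. The odd coefficients therefore sum to at least $\frac34$, and $\|W\|_n\ge3n/4$.

Assume the claim for $r$, and put $R=n^r$ and $S=c_rL^{(r+1)/2}$. Let $W(u,t)$ satisfy the hypothesis for $\varphi_{r+1}(u,t)=\varphi_r(u)+\omega(t)$. Suppose that $\|W\|_{nR}\le e^{S'}$, where $S'=cS\sqrt L$. We derive a contradiction when $c>0$ is a small constant.

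\noindent\textbf{Part 1: Truncation.} Let $D=\lceil S'/L\rceil$, so $D\le2cS/\sqrt L$. The terms of $W$ of total degree above $D$ have $\|\cdot\|_R$-norm at most $e^{S'}n^{-D}\le1$. Delete them, and write the rest as
\[
\widetilde W(u,t)=\sum_{i\le D}W_i(u)t^i,\qquad M_i=\|W_i\|_R\le e^{S'}.
\]
The polynomial $W(\cdot,0)$ satisfies the hypothesis for $\varphi_r$. By induction, $M_0\ge e^S-1\ge e^{S-1}$.

Let $0<t\le1$. On $Q_+=[R/2,R]^r$ we have $\varphi_{r+1}(u,\pm t)\ge1$. On $Q_0=[-R,-R/2]^r$ we have $\varphi_{r+1}(u,\pm t)=\pm t$. Since $|W-\widetilde W|\le1$ at these points, the hypothesis gives
\begin{equation}\label{eq:two}
\widetilde W(u,\pm t)\ge-1\quad(u\in Q_+),\qquad\qquad\pm\widetilde W(u,\pm t)\ge-2/t\quad(u\in Q_0).
\end{equation}

\noindent\textbf{Part 2: A dominant power.} Consider the convex piecewise linear function
\[
T(\lambda)=\max_{i:M_i>0}(\log M_i+i\lambda),\qquad\lambda\in[-S/4,-S/8].
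\]
Since $T\ge S-1\ge0$, any index attaining the maximum satisfies $i\le8S'/S=8c\sqrt L$. So $T$ has at most $9c\sqrt L$ linear pieces, and one of them has length at least $S/(72c\sqrt L)$. Let $i$ be its index and $\lambda$ its midpoint. The slopes are distinct integers, so at $\lambda$ every other line lies below $T$ by at least $S/(144c\sqrt L)$. For small $c$, this is at least $(B+2)D$, with $B$ from Fact~\ref{fact}(5). Put $t=e^\lambda$ and $H=M_it^i\ge e^{S-1}$. Then
\[
\sum_{j\ne i}M_jt^j\le De^{-(B+2)D}H\le\tfrac12e^{-BD}H .
\]

\noindent\textbf{Part 3: Parity.} Let $Q=Q_+$ if $i$ is odd, and $Q=Q_0$ if $i$ is even. By Fact~\ref{fact}(5), some $u\in Q$ has $|W_i(u)|t^i\ge e^{-BD}H$. The values $\widetilde W(u,\pm t)$ therefore have the signs of $W_i(u)(\pm t)^i$. Since $D=o(S)$, their magnitudes are at least
\[
\tfrac12e^{S-1-BD}>2e^{S/4}\ge2/t .
\]
If $i$ is odd, the two values have opposite signs, contradicting the first inequality in \eqref{eq:two}. If $i$ is even, they have the same sign, contradicting the second. So the claim holds with $c_{r+1}=c\,c_r$.
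\end{proof}

\subsection{Proof of Lemma~\ref{lem:wit}}

\begin{proof}
Both networks vanish when all coordinates are at most $-2$.

\noindent\textbf{Part 1: The network $\varphi_\star$.} Use the grid $\Gamma_n$ from Appendix~\ref{app:local}. By Fact~\ref{fact}(3), there is $c_0>0$ such that no polynomial $W(P,Q)$ of degree at most $c_0L$ has $W\cdot\min(P,Q)>0$ on $\Gamma_n$. By Fact~\ref{fact}(1), some probability measure on $\Gamma_n$ annihilates all these products. Let $\pi$ be its image under $u=(1+P-Q/2,\,1-Q/2)\in[0,2]^2$.

By \eqref{eq:min}, $\E_\pi\varphi_\star^2\ge1/(4n^2)$, and $\E_\pi[u^\alpha\varphi_\star]=0$ for $|\alpha|\le c_0L$. For larger $|\alpha|$,
\[
|\E_\pi[u^\alpha\varphi_\star]|\le2^{|\alpha|}\le e^{-c_0L^2}(2n)^{|\alpha|}.
\]
So Definition~\ref{def:exp} holds with $a=2$ and $c=3$.

\noindent\textbf{Part 2: The network $\varphi_r$.} Let $S=c_rL^{(r+1)/2}$ and $\mathcal W=\{W:\|W\|_{n^r}\le e^S/2\}$. By Lemma~\ref{lem:hier}, each $W\in\mathcal W$ has $W\varphi_r-|\varphi_r|<-\frac14$ somewhere on $[-n^{r-1},n^{r-1}]^r$. The set $\mathcal W$ is convex, and the probability measures on this cube form a weakly compact convex set. By the minimax theorem, there is a probability measure $\pi$ on the cube with
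\[
\E_\pi[W\varphi_r]\le\E_\pi|\varphi_r|-\tfrac14\qquad\text{for all }W\in\mathcal W .
\]
Taking $W=0$ gives $\E_\pi\varphi_r^2\ge\frac1{16}$. Taking $W=\pm\frac12e^Sn^{-r|\alpha|}u^\alpha$ gives
\[
|\E_\pi[u^\alpha\varphi_r]|\le2e^{-S}n^{r|\alpha|}\cdot rn^{r-1}.
\]
So Definition~\ref{def:exp} holds with $a=(r+1)/2$ and $c=r$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:emb}}

\begin{proof}
Take $\pi$, $c$ and $S$ from Definition~\ref{def:exp}. Put $\delta=1/n$, $A=n^{c+2}$ and $D=\lceil S/L\rceil$. Note that $D=\mathrm{polylog}(n)$.

\noindent\textbf{Part 1: Placing the witness in a small ball.} For $g=(g_0,\dots,g_r)$, define
\[
u_i(g)=A\bigl(g_i+\delta-\|g\|_2^2/\delta\bigr),\qquad i=1,\dots,r .
\]
If $\|g\|_2=t\delta$ with $t\ge2$, then $u_i(g)\le A\delta(t+1-t^2)\le-2$. Hence $\varphi\circ u$ vanishes outside the ball $\mathcal B=B_{2\delta}$. Choose $\kappa=n^{-O(1)}$ so that $F=\kappa\,\varphi\circ u$ satisfies $|F|\le\frac12$. On $\mathcal B$, the function $F$ is $n^{O(1)}$-Lipschitz.

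Draw $u\sim\pi$, and set $g_i=u_i/A$ for $i\ge1$ and $g_0=\pm\sqrt{\delta^2-\|u\|_2^2/A^2}$, with a uniform sign. Then $\|g\|_2=\delta$ and $u(g)=u$. Let $\sigma_0$ be the law of $g$. Let $\sigma$ be its convolution with the uniform distribution on a centered cube of side $e^{-n}$. Then $\sigma$ is supported in $\mathcal B$, has density at most $e^{mn}$, and satisfies $\E_\sigma F^2\ge n^{-O(1)}$.

\noindent\textbf{Part 2: Restoring the moments.} Let $\beta=\gamma(\mathcal B)=\Theta(n^{-m})$, $\mathcal Q=[-1,1]^m$ and $K=(D+1)^{2m}$. For large $n$, $K\cdot\mathrm{vol}(\mathcal B)\le\frac12$. By Fact~\ref{fact}(4), every polynomial $V$ of degree at most $D$ satisfies $\sup_{\mathcal Q}|V|\le2K\int_{\mathcal Q\setminus\mathcal B}|V|$. Therefore
\[
\Bigl|\beta\E_\sigma V-\int_{\mathcal B}V\,d\gamma\Bigr|\le4\beta K\int_{\mathcal Q\setminus\mathcal B}|V| .
\]
By the Hahn--Banach theorem, there is a function $\xi$ supported on $\mathcal Q\setminus\mathcal B$, with $|\xi|\le4\beta K=o(1)$, such that $\int\xi V=\beta\E_\sigma V-\int_{\mathcal B}V\,d\gamma$ for all such $V$. Define
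\[
\nu=\gamma|_{\R^m\setminus\mathcal B}+\beta\sigma-\xi(g)\,dg .
\]
The Gaussian density is bounded below on $\mathcal Q$, so $\nu\ge0$. By construction, $\nu$ and $\gamma$ have the same moments up to degree $D$. In particular, $\nu$ is a probability measure. Moreover, $d\nu/d\gamma\le e^{O(n)}$ and $\E_\nu F^2=\beta\E_\sigma F^2\ge n^{-O(1)}$. This proves the first item.

\noindent\textbf{Part 3: Hermite coefficients.} The recurrence $\sqrt{j+1}\,H_{j+1}(t)=tH_j(t)-\sqrt j\,H_{j-1}(t)$ gives $\|H_\alpha\|_1\le2^{|\alpha|}$. Both $\nu-\gamma$ and $F$ are supported in $\mathcal Q$, so $|a_\alpha|,|b_\alpha|\le2^{|\alpha|+1}$. For $|\alpha|>D$ this proves the second item, because $e^{-S}n^{|\alpha|}\ge1$.

Now let $|\alpha|\le D$. Then $a_\alpha=0$ and $b_\alpha=2\beta\E_\sigma[FH_\alpha]$. Replacing $\sigma$ by $\sigma_0$ changes $b_\alpha$ by at most $n^{O(1)}4^{|\alpha|}e^{-n}$. Under $\sigma_0$, the value of $F$ does not depend on the sign of $g_0$, and averaging over that sign removes the odd powers of $g_0$ from $H_\alpha$. Substitute $g_i=u_i/A$ and $g_0^2=\delta^2-\|u\|_2^2/A^2$. This turns $H_\alpha$ into a polynomial in $u$ of degree at most $|\alpha|$ and $\|\cdot\|_1$-norm at most $2^{|\alpha|}$. By Definition~\ref{def:exp},
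\[
|b_\alpha|\le2^{|\alpha|+1}e^{-S}n^{c(|\alpha|+1)}+n^{O(1)}4^{|\alpha|}e^{-n}\le e^{-S}n^{C(|\alpha|+1)}
\]
for a sufficiently large constant $C$.
\end{proof}

\end{document}
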